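# Fully Dynamic Exact Minimum Cut in Deterministic Subpolynomial Worst-Case Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that maintains the exact minimum cut of an unweighted multigraph of size at most $m$, under edge insertions and deletions, in $m^{o(1)}$ worst-case time per update. There is no restriction on the value of the cut. The best previous bounds for unrestricted cut values were polynomial, even for randomized algorithms on simple graphs.

## 1. Introduction

Let $G$ be an unweighted undirected multigraph on $n$ vertices that undergoes edge insertions and deletions. We want to maintain its minimum cut value $\lambda$ exactly. The main previous results are below. They are deterministic and worst-case unless marked otherwise.

| Source | Update time | Restriction |
|---|---|---|
| Thorup [Tho] | $\tilde O(\lambda_{\max}^{14.5}\sqrt n)$ | $\lambda\le\lambda_{\max}$ |
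| Goranci et al. [GHN+] | $\tilde O(n)$, randomized | simple graphs |
| Jin, Sun, Thorup [JST] | $n^{o(1)}$ | $\lambda\le(\log n)^{o(1)}$ |
| de Vos ⓡ Christiansen [dVC] | $\tilde O(\lambda_{\max}^{5.5}\sqrt n)$ | $\lambda\le\lambda_{\max}$ |
| [dVC] | $\tilde O(\min\{m^{11/12},m^{11/13}n^{1/13},n^{3/2}\})$, amortized | simple graphs |
| El-Hayek, Henzinger, Li [EHL] | $n^{o(1)}$, amortized | $\lambda\le 2^{O(\log^{3/4-c}n)}$, $c>0$ |
| Kenneth-Mordoch, Krauthgamer [KK] | $\tilde O(n^{12/13})$, randomized | simple graphs |
| [KK] | $n^{1+o(1)}$, or $\tilde O(n)$ amortized | simple graphs |
| [KK] | $\tilde O(n^{3/2})$ | none |

**Theorem 1.** Let $n\ge2$ and let $m$ be an upper bound on $n+|E|$. There is a deterministic algorithm that maintains $\lambda$ exactly, with preprocessing time $m\Gamma$ and worst-case update time $\Gamma$, where
$$\Gamma=\exp\big(O(\log^{19/20}m\,\log\log m)\big)=m^{o(1)}.$$
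When $G$ is connected, the algorithm also represents a minimum cut. It can report the side of any vertex in time $\Gamma$ and list the cut edges in time $\lambda\Gamma$.

The update time is $n^{o(1)}$ for simple graphs and for multigraphs with polynomially many edges. By capping edge multiplicities at $\lambda_{\max}+1$, it also replaces the bound $\tilde O(\lambda_{\max}^{5.5}\sqrt n)$ of [dVC] by $(\lambda_{\max}n)^{o(1)}$.

**Approach.** Suppose $\lambda$ is close to a known value $k$. We can afford about $k$ time on a part of the graph once for about every $k$ updates there, and cut values barely change in between. We use this to maintain a compact recursive description of a family that contains every cut of value at most $1.01k$ (Sections 4 and 5).

The family can have $\Omega(n^2)$ members, and one update can change the values of a constant fraction of them. However, wherever the description offers two independent choices, each ranges over a chain of nested sets. The cut values then form a Monge matrix, whose exact minimum we maintain in polylogarithmic time (Section 6). Section 3 removes the assumption on $\lambda$ and makes the bound worst-case.

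**Ideas taken from earlier work.** The expander hierarchy is from [GRST], and its use to represent small cuts is from [Li]. Refining clusters along small cuts appears in [HLRW, EHL]. Counting cuts through tree packings is due to Karger [Kar]. Monge structure was used for static minimum cut in [MN, GMW]. The passage from batches to worst-case updates follows [NSW, JS], and keeping the connectivity high with virtual edges follows [dVC].

## 2. Preliminaries

We assume $m$ is large. The constant hidden in $\Gamma$ may change from line to line.

For $X\subseteq V$, let $\partial X$ be the set of edges leaving $X$, and let $d(X)=|\partial X|$. For $X\subseteq C$, put
$$\mathrm{in}_C(X)=|E(X,C\setminus X)|,\qquad \mathrm{out}_C(X)=|E(X,V\setminus C)|.$$
A set $X$ *splits* $D$ if $\emptyset\ne X\cap D\ne D$. A *sum* of sets is their symmetric difference. The sums of members of a laminar family are closed under intersection. Hence a set built from $s$ members by unions, intersections and differences is a sum of at most $s$ members.

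All data is stored in balanced trees with path copying [DSST]. At a polylogarithmic overhead, any structure can therefore be copied in constant time, and the copies can be modified independently.

### 2.1 Results we cite

A multigraph $Q$ with integer node weights $\mu\ge\deg_Q$ is *$\psi$-expanding* if every cut $(X,\bar X)$ has at least $\psi\min\{\mu(X),\mu(\bar X)\}$ edges.

**Fact A** ([Li, Theorem 3.2], following [GRST]). There is $\gamma=\exp(O(\log^{4/5}m\log\log m))$ with the following property. Given a connected multigraph $Q$ with $O(m)$ edges and an integer $K\ge1$, one can deterministically partition its nodes in time $|E(Q)|(\gamma K)^{O(1)}$ so that:

- at most $|E(Q)|/K$ edges join different parts;
- each part induces a $1/(\gamma K)$-expanding graph, where $\mu(x)$ is the number of edges from $x$ to its own part plus $K$ times the number to other parts.

This is Li's theorem with $r=\log^{1/5}m$, $\beta=1/\gamma$ and $\phi=\beta/K$.

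**Fact B** ([SW, Theorem 1.3]). Suppose $s$ edges are deleted from a $\psi$-expanding graph whose total weight is polynomial in $m$. In deterministic time $O(s\psi^{-2}\log m)$, one can find a node set of weight at most $20s/\psi$ whose removal leaves a $(\psi/12)$-expanding graph.

To obtain this form, attach $\mu(x)$ loops to every node $x$, which gives conductance at least $\psi/2$. If $s$ exceeds $\psi/20$ times the total weight, remove all nodes. Otherwise apply [SW].

**Fact C.** Let $k\ge100$, and let $Q$ be a multigraph in which every cut has at least $0.4k$ edges. For any collection of cuts with at most $1.2k$ edges each, some spanning tree crosses at least half of them at most 12 times.

Indeed, $Q$ has $\lfloor0.2k\rfloor\ge0.19k$ edge-disjoint spanning trees [NW, Tut]. At most $1.2k/13$ of these, which is fewer than half, cross a given cut 13 or more times.

### 2.2 Two subroutines

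The first subroutine is a local version of Dinic's algorithm, as in [OZ].

**Lemma 2.** Let the nodes of a multigraph $Q$ have prices $p(x)\in[\eta k,\infty]$. Suppose that the edges at any node of finite price, with the prices of their other ends, can be listed in time $L$. Given a nonempty node set $A$, in time $L\eta^{-O(1)}$ one can find $X\supseteq A$ minimizing $d_Q(X)+p(X)$, or report that the minimum exceeds $2k$.

*Proof.* Join each $x\notin A$ to a new sink with capacity $p(x)$. The minimum equals $p(A)$ plus the maximum flow from $A$ to the sink. Run Dinic's algorithm, and stop if this total exceeds $2k$.

Call a node *full* if it lies in $A$ or its sink edge is saturated. At the start of a phase there are at most $2/\eta$ full nodes. On a shortest augmenting path, every node except the sink and its predecessor is full. So a phase reads only the lists of full nodes, and its layered graph has depth $O(1/\eta)$. The depth increases with each phase, so there are $O(1/\eta)$ phases. At termination, the nodes reachable from $A$ are full and form a minimizer. ∎

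A matrix $f$ is *Monge* if $f(i,j')-f(i,j)$ is nonincreasing in $i$ whenever $j<j'$. This condition is invariant under transposition. A *quadrant update at $(x,y)$* adds a constant to all entries with $i\ge x$ and $j\ge y$.

**Lemma 3.** Let an initially zero matrix with $O(n)$ rows and columns undergo quadrant updates that keep it Monge. A minimum entry can be maintained deterministically, with constant initialization time and $\log^{O(1)}n$ worst-case time per update.

*Proof.* Index rows and columns by $0,\dots,n'-1$, where $n'$ is a power of two. Single entries can be evaluated with a two-dimensional segment tree whose nodes are allocated on demand. All intervals below are dyadic. Say that $x$ *cuts* $I$ if $x-1,x\in I$.

Let $J$ be a column interval with halves $J_0<J_1$. The difference
$$\min_{j\in J_1}f(i,j)-\min_{j\in J_0}f(i,j)$$
is nonincreasing in $i$. Store the first row $\mathrm{row}(J)$ at which it is negative, with default value $n'$ (compare [OvL]). Define $\mathrm{col}(I)$ symmetrically for row intervals $I$.

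Given these values for the proper subintervals of $J$, the minimum of a row over $J_0$ or $J_1$ is found by descent. Then $\mathrm{row}(J)$ is found by binary search. An update at $(x,y)$ can change $\mathrm{row}(J)$ only if $y$ cuts $J$, and $\mathrm{col}(I)$ only if $x$ cuts $I$. We recompute these $O(\log n)$ values, shortest intervals first.

Call $I\times J$ *critical* if $|I|,|J|\ge2$, $\mathrm{row}(J)$ cuts $I$, and $\mathrm{col}(I)$ cuts $J$. Each interval belongs to $O(\log n)$ critical rectangles. We store the position of a minimum of each critical rectangle. Initially there are none.

Suppose $I\times J$ is neither critical nor a single entry. Up to symmetry, $|J|\ge2$ and $\mathrm{row}(J)$ does not cut $I$. Then all rows of $I$ attain their minimum over $J$ in the same known half of $J$. So we can find the minimum of any dyadic rectangle, including the whole matrix, by halving until we reach a critical rectangle or a single entry.

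If $x$ does not cut $I$ and $y$ does not cut $J$, the update is constant on $I\times J$ and does not affect whether it is critical. This leaves $O(\log^2n)$ critical rectangles to recompute. We process them in order of increasing area, each by querying its two halves. ∎

## 3. Reduction to a few batches

Put $\zeta=\lceil\log^{1/20}m\rceil$ and $z=2\zeta+2$. Sections 4–6 prove the following.

**Theorem 4.** Let $k\ge100$ be an integer. There is a deterministic data structure for $k$-edge-connected multigraphs with $O(m)$ edges that is built in time $m\Gamma$. It accepts up to $z$ successive batches of updates, provided each leaves the graph $k$-edge-connected. A batch of $B$ updates takes time $B\Gamma$.

The structure reports either $\infty$ or the value of a cut, and it reports $\lambda$ whenever $\lambda\le1.01k$. For the reported cut, it answers side queries in time $\Gamma$ and lists the edges in time $k\Gamma$.

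We now deduce Theorem 1. Replace every edge by 101 parallel copies, and rescale $m$ accordingly. Use the scales $k_1=100$ and $k_{i+1}=\lfloor1.01k_i\rfloor$, up to $2m/n$. If $G$ is connected, one of these $O(\log m)$ scales satisfies $k<\lambda\le1.01k$. We treat each scale $k$ separately.

Fix a vertex $o$. A *patch* for $G$ is a multiset $F$ of edges incident with $o$ such that $G+F$ is $(k+1)$-edge-connected. The star with $k+1$ edges from $o$ to every other vertex is a patch of size $O(m)$. It contains every inclusion-minimal patch. The next argument is Frank's [Fra].

**Lemma 5.** If $s$ insertions can make $G$ $(k+1)$-edge-connected, then every inclusion-minimal patch $F$ has $|F|\le2s$.

*Proof.* Call a nonempty set $X\subseteq V\setminus\{o\}$ *tight* if $d_{G+F}(X)=k+1$. By minimality, every edge of $F$ enters a tight set. By submodularity, the union of two intersecting tight sets is tight, so the maximal tight sets are disjoint. Each such set $X$ needs $|F\cap\partial X|$ inserted edges, and an inserted edge serves at most two of the sets. ∎

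A *snapshot* of $G$ is a minimal patch $F$ together with the structure of Theorem 4 for $G+F$. Put $b=\lceil m^{1/\zeta}\rceil$, so that $b\le\Gamma$ and $m\le b^\zeta=O(m)$.

**Lemma 6.** Suppose we are given a patch $F$ of size $O(m)$, a structure for $G+F$, and $B=O(m)$ updates that turn $G$ into $G'$. A snapshot of $G'$ can be computed in time $(|F|+B)\Gamma$. Its structure has received one more batch than the given one. Temporary structures receive at most $\zeta+2$ more.

*Proof.* For each deleted edge $uv$, add $ou$ and $ov$ to $F$, omitting loops. The result $F'$ is a patch for $G'$, because a cut containing $uv$ contains $ou$ or $ov$. One batch gives a structure $\Sigma_0$ for $G'+F'$.

Now delete the edges of $F'$ one at a time, and reinsert an edge if its deletion makes the reported value equal to $k$. The graph stays $k$-edge-connected, so these tests are correct. The surviving edges form a minimal patch.

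This takes fewer than $b^{\zeta+1}$ single updates. To execute them, keep structures $\Sigma_1,\dots,\Sigma_{\zeta+1}$. Whenever the number of updates is a multiple of $b^{\zeta+1-i}$, recompute $\Sigma_i$ from a copy of $\Sigma_{i-1}$ by one batch of at most $b^{\zeta+2-i}$ updates. Then $\Sigma_{\zeta+1}$ is always current, and the total time is $O(\zeta b|F'|)\Gamma$. Finally, apply the net change as one batch to a copy of the given structure. ∎

**Proof of Theorem 1.** Let $G_t$ be the graph after $t$ updates, and let $B_j=b^{\zeta-j}$ for $0\le j\le\zeta$. At every time $t$ divisible by $B_j$, start a *stage-$j$ job* that computes a snapshot of $G_t$.

- A stage-0 job builds a structure for $G_t$ plus the full star, and applies Lemma 6.
- For $j\ge1$, the job applies Lemma 6 to the newest finished result of stage $j-1$.
- A stage-$j$ result is declared *void* if its patch has more than $8B_j$ edges. A job that starts from a void result returns void.

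For $j<\zeta$, the work is spread over the next $B_j$ updates. Stage-$\zeta$ jobs, and all jobs at time 0, run immediately. Thus the input of a stage-$j$ job is at most $2B_{j-1}$ updates old, and the job takes time $O(B_{j-1})\Gamma$. A stage-0 job takes time $m\Gamma$. The worst-case time per update, over all stages and scales, is $\Gamma$. No structure receives more than $z$ batches. The memory of a stage-0 job and of everything derived from it can be reused after $O(m)$ updates.

Suppose $G_t$ is $(k+1)$-edge-connected. The stage-$\zeta$ result at time $t$ derives from a stage-$j$ result that is at most $2(B_j+B_{j+1}+\cdots)\le4B_j$ updates old. By Lemma 5 and induction on $j$, none of these results is void, and the final patch is empty.

We output the least value reported at a scale whose current result is non-void and has an empty patch, divided by 101. If there is no such scale, $G_t$ is disconnected and we output 0. Every finite value considered is a cut value of $G_t$, and the scale with $k<\lambda\le1.01k$ reports $\lambda$. ∎

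## 4. A slowly changing hierarchy

From now on $G$ is $k$-edge-connected, and statements about $G$ refer to moments between batches. Let $h=\lceil\log^{1/10}m\rceil$. Let $K=O(m^{1/h})$ be an integer such that $K^h$ always exceeds the number of edges. Put
$$H=(z+1)h+1,\qquad \psi=\frac1{12^z\gamma K},\qquad \Lambda_0=\frac{20h}{\psi}\Big(1+\frac{20}{K\psi}\Big)^h,$$
$$\Lambda=(2^{z+1}\Lambda_0)^{z+1},\qquad q_0=\lceil2000\cdot2^{H+z}\Lambda\rceil,\qquad q=11q_0^2.$$
Since $\log\Lambda_0=O(\log^{9/10}m\log\log m)$, we have $q\le\Gamma$. We write $\mathrm{poly}$ for $q^{O(1)}$.

### 4.1 A tree that approximates all cuts

We keep a rooted tree $T$ with leaf set $V$. Let $V_x$ be the set of leaves below node $x$. Each node stores $|V_x|$ and $\partial V_x$.

A *tower* joins a forest with leaf set $V$ and at least two trees into one tree, as follows. Its first *level* is a multigraph on the roots, with one *copy* of each edge of $G$ that joins different trees. Apply Fact A to this level. For each part create a new node, its *hub*. Attach each node $x$ of the part to the hub by a *link* of weight $\mu(x)\ge d(V_x)$. The next level is the multigraph on the hubs, with a new copy of each copy that joins different parts. Continue until one hub remains, which takes at most $h$ levels.

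Initially $T$ is a tower on $V$. Each batch will remove some links from $T$ and add at most one tower. So root-to-leaf paths have at most $H$ nodes. Old levels are retained even when $T$ no longer uses their links.

Every copy has a *support*, which is a path between its ends:

- In the first level of a tower, it consists of the original edge and the links from its endpoints to their roots when the tower was built.
- In a later level, it consists of the corresponding copy in the previous level and the links at that copy's two ends.

Edges, copies and links are *live* until they *die*. An edge dies when it is deleted. A copy dies when an element of its support dies. In each batch we process the levels in order of creation. In each part that loses copies, we remove nodes by Fact B, and the links of the removed nodes at that level die. What remains of each part is always $\psi$-expanding.

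We maintain the following invariant.

> **(I)** After $j$ batches, the link from each node $x$ to its parent in $T$ is live and has weight at least $2^{-j}d(V_x)$.

**Lemma 7.**

(a) In a batch of $B$ updates, the dying links have total weight at most $\Lambda B$. They are found in time $B\cdot\mathrm{poly}$.

(b) Every $S\subseteq V$ is a sum of sets $V_x$ with $\sum_x d(V_x)\le2^z\Lambda\,d(S)$.

*Proof.* For (a), call an edge, copy or link *bad* if it dies in this batch.

For (b), label each vertex by its side of $S$. In order of creation, give each hub the label of larger total $\mu$-weight among the remaining nodes of its part, breaking ties arbitrarily. Call a live edge, copy or link *bad* if its ends have different labels.

In both cases two properties hold. First, every bad copy has a bad element in its support. Second, if a level has $c$ bad copies, its bad links have total weight at most $20c/\psi$. The latter follows from Fact B in (a) and from expansion in (b).

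A link of weight $\mu$ supports at most $\mu/K$ copies in the next level. So the next level has at most $c(1+20/(K\psi))$ bad copies. Consequently, a tower with $c$ bad copies in its first level has bad links of total weight at most $\Lambda_0c$.

Let $s$ be the number of bad edges of $G$, and let $W_i$ be the weight of the bad links in the first $i$ towers. By (I), a link of weight $\mu$ supports at most $2^z\mu$ copies in the first level of any later tower. Hence
$$W_i\le W_{i-1}+\Lambda_0(s+2^zW_{i-1}),$$
and so $W_{z+1}\le\Lambda s$. The same computation bounds the number of bad copies. This proves (a).

For (b), $S$ is the sum of the sets $V_x$ whose parent link in $T$ is bad, and possibly $V$. Now apply (I). ∎

**Updating $T$.** In steps 1 and 2, all sets and boundaries refer to the old tree and the old graph.

1. Select each node whose parent link died. Let $Z$ consist of the updated edges and the boundaries of the selected nodes.
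2. Process the depths of $T$ from the bottom up. Select a non-root node $y$ if more than $d(V_y)$ edges of $Z$ have an endpoint in $V_y$. After finishing a depth, add the boundaries of its selected nodes to $Z$.
3. Detach all selected nodes from their parents, and drop the nodes that have no vertex below them. If several trees remain, join them by a tower.

Each depth at most triples $|Z|$. So $|Z|\le3^H(1+2^z\Lambda)B$.

Consider an unselected non-root node $y$. An edge in its new boundary was in its old boundary, was inserted, or was in the boundary of a selected descendant. In the last two cases the edge was counted when $y$ was examined. Thus $d(V_y)$ at most doubles, and (I) is preserved.

An edge outside $Z$ keeps its path in $T$. So only edges of $Z$ move between boundary lists or enter the new tower, and the batch takes time $B\cdot\mathrm{poly}$.

The root always has at least two children. Hence every selected node has at least $k$ boundary edges, all in $Z$, and at most $2H|Z|/k$ nodes are selected. Only their ancestors change their leaf sets. It follows that $(B/k)\cdot\mathrm{poly}$ nodes are changed, dropped or created.

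### 4.2 Hierarchies and regions

A *hierarchy* is a laminar family of nonempty sets that contains $V$ and is maintained with these guarantees:

- Each vertex lies in at most $H$ members, which can be listed in time $\mathrm{poly}$. Each member stores its size and its boundary.
- Construction takes time $m\cdot\mathrm{poly}$.
- A batch of $B$ updates takes time $B\cdot\mathrm{poly}$, and adds or removes at most $(B/k)\cdot\mathrm{poly}$ members. A set may be removed and added again in the same batch.

The *children* of a member are the maximal members properly contained in it. They need not cover it.

A batch *hits* a set if at least $k/q^3$ of its updates have an endpoint in the set. After a batch, pick one vertex in each member that was added, removed or hit. Call the current members that contain a picked vertex *dirty*. At construction, all members are dirty. The following properties are immediate.

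- **(D1)** A batch makes at most $(B/k)\cdot\mathrm{poly}$ members dirty. At construction there are $O(n)=O(m/k)$. We can therefore spend time $k\cdot\mathrm{poly}$ on each dirty member.
- **(D2)** A member that is not dirty contains no dirty, added or removed member.
- **(D3)** Since a member was last dirty, at most $zk/q^3\le k/q^2$ updates have had an endpoint in it.

We first extract a hierarchy from $T$. Consider the leaves and the nodes with at least two children. Examine such a node $x$ whenever it is created, $V_x$ changes, or $V_x$ is hit. Call $V_x$ a *region* if $d(V_x)\le q_0k/2$ at its last examination. By Section 4.1, the regions form a hierarchy. Every region has at most $q_0k$ boundary edges.

If $d(S)\le2k$, Lemma 7(b) writes $S$ as a sum of sets $V_x$ with total boundary at most $q_0k/4$. All these sets are regions, and each one other than $V$ has boundary at least $k$. So $S$ is a sum of at most $q_0$ regions.

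### 4.3 Clusters

**Lemma 8.** For any $\nu=q^{O(1)}$ there is a hierarchy, whose members we call *clusters*, such that:

- **(H1)** $d(C)\le qk$ for every cluster $C$;
- **(H2)** every $S$ with $d(S)\le2k$ is a sum of at most $q$ clusters;
- **(H3)** if $C$ is a cluster and $\emptyset\ne X\subsetneq C$ is a sum of at most $\nu$ clusters, then $\mathrm{in}_C(X)\ge0.4k$.

*Proof.* We partition each region $C$ into *pieces*. The partitions of dirty regions are recomputed from the bottom up. The *blocks* of $C$ are the pieces of its children.

Start with the single piece $C$. As long as possible, find a piece $P$ and a union $X\subsetneq P$ of $s$ blocks such that

- some block in $X$ has at least $k/(2\nu)$ edges to $V\setminus P$, and
- $\mathrm{in}_P(X)+0.04ks/\nu\le0.45k$,

and replace $P$ by $X$ and $P\setminus X$. The region $V$ is never divided.

If there are $p\ge2$ pieces, then
$$pk\le\sum_P d(P)\le q_0k+0.9k(p-1).$$
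So $p\le10q_0$, and the total boundary of the pieces is at most $10q_0k$. Hence only $\mathrm{poly}$ blocks meet the first condition, and we find them by scanning the boundaries of the pieces.

From each such block, run Lemma 2 on $G[P]$ with the blocks contracted. Blocks have price $0.04k/\nu$, and vertices in no block have price $\infty$. If the minimizer is $P$ itself with value at most $0.45k$, then $P$ consists of at most $12\nu$ blocks. In that case, repeat with each other block in turn priced $\infty$. The total time for $C$ is $k\cdot\mathrm{poly}$.

All pieces but one are stored as lists of at most $12\nu$ blocks, and the remaining piece is the default. So the pieces containing a vertex can be listed from the bottom up. The clusters are the pieces, omitting those that equal a single block and so are already present. By (D1) and (D2) they form a hierarchy. Property (H1) follows from (D3). Property (H2) holds because each region is a disjoint union of at most $10q_0$ clusters.

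For (H3), choose a piece $P\subseteq C$ that is split by $X$ and belongs to an inclusion-minimal region. Then $X$ splits no block in $P$. Each cluster in the sum for $X$ contains $P$, is disjoint from $P$, or lies in one block of $P$. So one of $P\cap X$ and $P\setminus X$ is a union $Y$ of at most $\nu$ blocks.

Suppose that $\mathrm{in}_P(Y)\le0.41k$ when $P$ was computed. Then $\mathrm{out}_P(Y)\ge0.59k$, so $Y$ met both conditions for dividing $P$. This is a contradiction. By (D3), we now have $\mathrm{in}_C(X)\ge\mathrm{in}_P(Y)\ge0.4k$. ∎

We use Lemma 8 with the following values. Each is a fixed polynomial in $q$, and $q$ does not depend on $\nu$.
$$r=4(50q^2+1)^{25},\qquad a=q+3r,\qquad t=qa,$$
$$N=2\big((23t+13)^{12}(100a(23t)^3+1)\big)^{12},\qquad \nu=23t(N+1)(rq^2+1).$$

## 5. Describing all near-minimum cuts

### 5.1 Patterns and classes

For subsets of a cluster $C$, define the pseudometric
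$$\mathrm{dist}_C(X,Y)=|\mathrm{in}_C(X)-\mathrm{in}_C(Y)|+\mathrm{out}_C(X\triangle Y).$$
If $X$ and $Y$ differ only inside a child $D$, then
$$\mathrm{dist}_C(X,Y)\le\mathrm{dist}_D(X\cap D,\,Y\cap D).\tag{1}$$
Indeed, an edge from $X\triangle Y$ to $V\setminus D$ contributes at most one to the left side, whether or not it leaves $C$.

Each cluster will have some *classes*. A class $\tau$ is a family of subsets of the cluster, with a distinguished member $R_\tau$, its *representative*. We define the classes of $C$ from those of its children.

A *pattern* of $C$ is a nonempty set $R\subseteq C$ that splits at most two children, such that $R\cap D$ is a representative of $D$ for each split child $D$. Its *variants* are the sets obtained by replacing these representatives, independently, by any members of their classes. A subset of $C$ is *local* if it lies in the union of at most $q$ children. A pattern $R$ is

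- *open* if $R\ne C$, $\mathrm{in}_C(R)\le1.1k$, and some $Y\in\{R,C\setminus R\}$ is local with $\mathrm{out}_C(Y)\ge0.3k$;
- *closed* if $R\ne V$, $R$ is local, and $d(R)\le1.1k$.

A pattern may be both. Open patterns describe cuts that continue outside $C$. Closed patterns describe complete cuts.

We process the dirty clusters from the bottom up. For a dirty $C$, list its open patterns. Greedily choose a maximal subfamily with pairwise distances greater than $k/q$; these are the representatives. Assign each open pattern to a representative within distance $k/q$. A class consists of all variants of the patterns assigned to one representative. We store only these patterns, each as a sum of clusters.

The *weight* of a class $\tau$ of $C$ is $w(\tau)=\mathrm{in}_C(R_\tau)$, measured in the current graph.

**Lemma 9.** For every cluster $C$:

(a) Distinct patterns have no common variant, so the classes are disjoint. Every member of a class splits $C$. Every variant of an open or closed pattern is a sum of at most $q^2$ clusters.

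(b) Every $X\in\tau$ satisfies $\mathrm{dist}_C(X,R_\tau)\le0.001k$. Moreover, $0.4k\le w(\tau)\le1.11k$.

(c) There are at most $r$ classes.

*Proof.* (a) Use induction on the height of $C$. A variant determines its pattern, because the classes of each child are disjoint and their members split that child. If $\ell_j$ bounds the number of summands at height $j$, then $\ell_j\le1+q+2\ell_{j-1}$. Thus $\ell_j\le2^H(q+1)\le q^2$.

(b) Let $\rho_j$ bound the distance at height $j$. By (1), the distance is at most $2\rho_{j-1}+k/q$ when the class is built. Each later update with an endpoint in $C$ changes it by at most one. By (D3) we may take $\rho_j=2\rho_{j-1}+2k/q$ with $\rho_0=0$, which gives $\rho_j\le2^Hk/q\le0.001k$. The bounds on $w(\tau)$ follow from (H3) and (D3).

(c) Suppose $r+1$ representatives are chosen. In $G[C]$, contract the cells of their common refinement. By (a) and (H3), every cut of the resulting graph has at least $0.4k$ edges. By Fact C, some spanning tree crosses at least half of the $r+1$ sets at most 12 times.

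Root this tree, and list the at most $qk$ edges of $\partial C$ in preorder of their endpoints in $C$. For each of those sets $R$, the listed edges that touch $R$ form a sum of 12 possibly empty intervals, or the complement of such a sum. Record which case holds. Also record the 24 interval endpoints and $\mathrm{in}_C(R)$, each rounded down to a multiple of $k/(50q)$.

There are at most $2(50q^2+1)^{25}=r/2$ possible records, so two representatives have the same record. Their distance is at most $25k/(50q)<k/q$, a contradiction. ∎

### 5.2 Listing patterns

Fix a cluster $C$. The *atoms* of a child $D$ are the cells of the common refinement of its representatives. If $D$ has no classes, it is a single atom. The boundaries of the atoms of $D$ total at most $qk+2.22rk\le ak$. So $D$ has at most $a$ atoms, each with at most $ak$ boundary edges. A local union of atoms has at most $t$ atoms.

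We can find the atom of a vertex in time $\mathrm{poly}$, since representatives are stored as sums of clusters. We can list the boundary of an atom in time $k\cdot\mathrm{poly}$, by scanning $\partial D$ and the boundaries of the clusters in those sums.

Call two atoms of children of $C$ *tied* if at least $0.01k/(23t)^2$ edges join them. Each atom is tied to at most $100a(23t)^2$ others. Among any $23t$ atoms, the untied pairs carry at most $0.01k$ edges in total. Call a set of atoms *cohesive* if it is connected under ties. We identify a set of atoms with its union.

**Lemma 10.** Let $v$ be an atom.

(a) At most $N$ cohesive sets $X\ni v$ have at most $23t$ atoms and $\mathrm{in}_C(X)\le1.2k$.

(b) Those with at most $t$ atoms and $\mathrm{in}_C(X)\le1.1k$ can be listed in time $k\cdot\mathrm{poly}$.

*Proof.* (a) Suppose there are $N+1$ such sets. In $G[C]$, contract each atom that occurs in them, and contract the rest of $C$ to one node. By (H3) and the choice of $\nu$, Fact C applies. Take a spanning tree that crosses at least half of the sets at most 12 times.

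Each such set $X$ induces at most 12 components of the tree. Given one atom of a component, a depth-first search of that component examines at most $23t+12$ tree edges and rejects at most 12. So there are at most $(23t+13)^{12}$ possibilities for the component.

The first component contains $v$. By cohesiveness, each further component can be entered at an atom tied to one already found. This gives at most $100a(23t)^3$ choices, plus the choice to stop. So there are at most $N/2$ such sets, a contradiction.

(b) Work in $G[C]$ with the atoms contracted. Give atoms price $0.05k/t$ and all other vertices price $\infty$. Call a pair $(A,A^-)$ of atom sets *feasible* if some $X\supseteq A$ that is disjoint from $A^-$ has $\mathrm{in}_C(X)+p(X)\le1.15k$. Such an $X$ has at most $23t$ atoms. Lemma 2 tests feasibility.

Start from $(\{v\},\emptyset)$. At a feasible pair, take an atom outside $A\cup A^-$ that is tied to an atom of $A$, and branch on adding it to $A$ or to $A^-$. Discard infeasible pairs. If there is no such atom, output $A$. Every set requested in (b) is output, by following the branches that agree with it.

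An output set $A$ is a component, under ties, of its witness $X$. Hence $\mathrm{in}_C(A)\le1.16k$. The outputs are distinct, so by (a) there are at most $N$. Every feasible pair leads to an output, and the branching depth is $\mathrm{poly}$. So we make $\mathrm{poly}$ tests. ∎

We will also use the following consequence of $k$-edge-connectivity. If $d(R)\le1.2k$ and $R$ is partitioned into nonempty sets $R_1,R_2$, then
$$|E(R_1,R_2)|=\tfrac12\big(d(R_1)+d(R_2)-d(R)\big)\ge0.4k.\tag{2}$$

**Lemma 11.** A cluster has $\mathrm{poly}$ open patterns, and they can be listed in time $k\cdot\mathrm{poly}$. For each child $D$, only $\mathrm{poly}$ local patterns $R$ with $d(R)\le1.2k$ meet $D$. The closed ones among them can be listed in time $k\cdot\mathrm{poly}$.

*Proof.* By (2), a local pattern with $d(R)\le1.2k$ is cohesive. Applying Lemma 10 to each atom of $D$ proves the last two claims.

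Let $Y$ be the local set in the definition of an open pattern, and let $Y_1,\dots,Y_c$ be its components under ties. Then $\sum_i\mathrm{in}_C(Y_i)\le1.12k$. By (H3), $c\le2$. If $c=2$, each component has $\mathrm{in}_C(Y_i)\le0.72k$, and hence $\mathrm{out}_C(Y_i)\ge0.28k$.

So in either case each $Y_i$ has $\mathrm{in}_C(Y_i)\le1.1k$ and contains an atom incident with at least $0.28k/t$ edges of $\partial C$. There are at most $4qt$ such atoms, and we find them by scanning $\partial C$. Apply Lemma 10 to each. Then test all resulting sets, their pairwise unions, and the complements of these in $C$. ∎

### 5.3 Maintaining the closed patterns

A cluster may have many children, so we cannot relist all its closed patterns whenever it is dirty. Instead, we store each closed pattern with the children it meets, and say that it *involves* them. Its variants depend only on these children and their classes.

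After a batch, *mark* a cluster $D$ if it is dirty. Also mark $D$ if, for some added or removed cluster $C$, at least $0.4k/q$ edges of $\partial C$ have an endpoint in $D$. Here $\partial C$ is taken in the new graph for an added cluster, and in the old graph for a removed one. By (H1), each added or removed cluster causes $\mathrm{poly}$ marks, which are found in time $k\cdot\mathrm{poly}$.

Discard every stored closed pattern that involves a marked or removed cluster. Once the classes are rebuilt, list and store, without repetition, all closed patterns that involve a marked cluster.

**Lemma 12.** Every stored closed pattern $R$ is a local pattern of a current cluster, with $d(R)\le1.11k$. In particular, each cluster is involved in $\mathrm{poly}$ of them. Conversely, every closed pattern with $d(R)\le1.05k$ is stored.

*Proof.* Let $R$ involve $D_1,\dots,D_s$, where $s\le q$. While none of these is marked or removed, their classes are unchanged. By (D3), $d(R)$ changes by at most $k/q$ during that time.

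We claim that such a batch also cannot change whether the $D_i$ have a common parent, provided $d(R)\le1.2k$ before and after it. They have a common parent exactly when no cluster properly contains one of them and misses another. Such a cluster $C$ splits $R$. By (2), at least $0.4k$ edges of $\partial C$ have an endpoint in $R$. So adding or removing $C$ would mark some $D_i$. This proves the claim.

For the first statement, apply these observations forward from the time $R$ was stored, and use Lemma 11. For the converse, apply them backward to the last time some $D_i$ was marked. At that time $R$ was a closed pattern, so it was stored. ∎

**Lemma 13.** If $\emptyset\ne S\subsetneq V$ and $d(S)\le1.01k$, then $S$ or $V\setminus S$ is a variant of a stored closed pattern.

*Proof.* Suppose not. We show by induction that, for each cluster $C$ split by $S$, both $C\cap S$ and $C\setminus S$ belong to classes of $C$. This is a contradiction for $C=V$, which has no open patterns.

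By (H2), $S$ is a sum of at most $q$ clusters. Each of them contains $C$, is disjoint from $C$, or lies in a child of $C$. So, after complementing $S$ if necessary, $X=C\cap S$ is local. By (H3), $S$ splits at most two children.

By induction, $X$ and $C\setminus X$ are variants of patterns $R$ and $R'$. The sets $R$ and $C\setminus R'$ are local. By (1) and Lemma 9(b), both are within distance $0.002k$ of $X$.

Suppose first that $\mathrm{out}_C(X)\ge0.4k$. By (D2) and (D3), both $R$ and $R'$ were open patterns when $C$ was last dirty. So their variants belong to classes, as required.

Otherwise $\mathrm{out}_C(X)<0.4k$, and so $\mathrm{in}_C(X)>0.6k$. Then
$$d(S\setminus C)\le d(S)-\mathrm{in}_C(X)+\mathrm{out}_C(X)<k.$$
Hence $S\setminus C$ is empty, $S=X$, and $d(R)\le1.012k$. By Lemma 12, $R$ is stored, contrary to our assumption. ∎

## 6. Exact minimization

It remains to minimize $d$ exactly over the variants of each stored closed pattern.

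### 6.1 Derivation trees

Call a pattern *binary* if it splits two children. The *derivation tree* of a class has that class as its root, with the patterns assigned to it as children. Below each pattern hang separate copies of the derivation trees of the classes that the pattern uses. We do not build this tree explicitly. A member of any class occurring in the tree extends, along the path to the root, to a member of the root class.

**Lemma 14.**

(a) Each class used by a stored binary pattern, open or closed, is a chain under inclusion. Its derivation tree contains no binary pattern.

(b) For every vertex $v$, a derivation tree contains only $\mathrm{poly}$ occurrences of classes whose cluster contains $v$.

*Proof.* (a) The weights of the two classes total at most $1.11k$. So each has weight at most $0.71k$. Let $\sigma$ be one of them, with cluster $D$. If $X,Y\in\sigma$ are incomparable, then posimodularity of the cut function of $G[D]$ and Lemma 9(b) give
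$$2k\le d(X\setminus Y)+d(Y\setminus X)\le\mathrm{in}_D(X)+\mathrm{in}_D(Y)+\mathrm{out}_D(X\triangle Y)\le2w(\sigma)+0.002k.$$
This is impossible. A binary pattern below $\sigma$ would give a member $X$ with $\mathrm{in}_D(X)\ge0.8k$, which contradicts Lemma 9(b).

(b) Suppose a class $\sigma$ of $D$ occurs twice below a class $\tau$ of $C$. The two paths pass through the same sequence of clusters, so they diverge at two different patterns of one class. Extend $R_\sigma$ along both paths. By Lemma 9(a), this gives distinct sets $X,X'\in\tau$ with $X\cap D=X'\cap D=R_\sigma$.

The $w(\sigma)$ edges of $G[D]$ that leave $R_\sigma$ are cut by both sets, and so they are not cut by $X\triangle X'$. Therefore
$$k\le d(X\triangle X')\le2w(\tau)-2w(\sigma)+0.002k.$$
Call a class *heavy* if its weight exceeds $0.7k$, and *light* otherwise. All weights lie in $[0.4k,1.11k]$. So $\sigma$ can occur twice below $\tau$ only if $\tau$ is heavy and $\sigma$ is light.

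In that case, consider a path from $\tau$ to $\sigma$. Let $R$ be the pattern just above the first light class on the path. The heavy class to which $R$ is assigned occurs only once below $\tau$, and $\sigma$ occurs only once below that first light class. So $R$ determines the path. If $v\in D$, then $R$ belongs to one of at most $H$ clusters containing $v$. Lemmas 9(c) and 11 now give the bound. ∎

### 6.2 Minimizers

A *minimizer* for a class, or for the variants of a pattern, holds an objective $\Phi(X)$ and maintains its minimum over that family. An *operation* adds a multiple of one of the functions
$$1,\qquad [u\in X],\qquad [uv\in\partial X]$$
to the objective. In our use, the accumulated coefficients of the third kind are edge multiplicities, so they are never negative.

**Lemma 15.** Minimizers can be implemented so that an operation, or reporting a minimizing set as a sum of clusters, takes time $\mathrm{poly}$. A minimizer for a pattern can be initialized in time $\mathrm{poly}$ from minimizers for the classes it uses, with the sum of their objectives as its objective.

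*Proof.* A class minimizer holds one minimizer for each of its patterns. It applies each operation to all of them and takes the least value.

A minimizer for a pattern $R$ holds a constant and its own copy of a minimizer for each class used by $R$. A vertex outside the split children is on the same side in all variants, so we substitute its side into the operation. What remains is a constant together with one of the following: nothing, an operation inside one split child, or an edge between two split children. An operation inside a child is passed to that child's minimizer. This suffices unless $R$ is binary.

Let $R$ be binary, using classes $\sigma_1,\sigma_2$ of children $D_1,D_2$. Using the identity $[uv\in\partial X]=[u\in X]+[v\in X]-2[u\in X][v\in X]$, write the objective as
$$c+\Phi_1(X_1)+\Phi_2(X_2)-2\sum_{uv}[u\in X_1][v\in X_2],\qquad X_s\in\sigma_s.$$
The sum ranges over the edges between $D_1$ and $D_2$ that are currently in the objective. The two child minimizers hold $\Phi_1$ and $\Phi_2$.

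*Constrained queries.* Let $M=m^{10}$. Add $-M[u\in X]$ and $M[u'\in X]$ to a temporary copy of a child minimizer. This minimizes subject to $u\in X$ and $u'\notin X$, or shows that no member qualifies. Either constraint may be omitted.

For each class with no binary pattern in its derivation tree, we also keep a minimizer with the fixed objective $|X|$. It is built from those of the children by adding constants. A constrained query to it gives, for $u\in D_s$,
$$\mathrm{pos}(u)=\min\{|X|:u\in X\in\sigma_s\},$$
where $\mathrm{pos}(u)=n+1$ if no member contains $u$. Since $\sigma_s$ is a chain, a member $X$ contains $u$ exactly when $|X|\ge\mathrm{pos}(u)$.

*The matrix.* The *breakpoints* of $\sigma_s$ are $0$ and the positions of the vertices of $D_s$ that have appeared in operations on this pattern minimizer. They divide the chain into *segments* according to set size. For a breakpoint $i$, let $g_s(i)$ be the minimum of $\Phi_s$ over the segment starting at $i$. One constrained query computes it, using the vertices that define $i$ and the next breakpoint. Put $g_s(i)=\infty$ if the segment is empty or $i$ is not a breakpoint.

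We keep $g_1$ and $g_2$ in segment trees, and we maintain the matrix
$$f(i,j)=g_1(i)+g_2(j)-2\sum_{uv}[i\ge\mathrm{pos}(u)]\,[j\ge\mathrm{pos}(v)]$$
by Lemma 3. This matrix is Monge. The cross term of the objective is constant on each pair of segments, so the required minimum is $c+\min f$.

Initially the only breakpoints are 0, and $O(1)$ quadrant updates set up $f$. To perform an operation, first insert the positions of its vertices as breakpoints. Each insertion resets at most two rows or columns. Then add the new term to $f$, replacing each indicator $[u\in X]$ by the corresponding threshold function of the row or column index. This takes $O(1)$ quadrant updates. Finally, pass the appropriate terms to $\Phi_1$ and $\Phi_2$.

We represent $\infty$ by a number that is initially $M$. By Lemma 14(a), constrained queries never reach a binary pattern. So in Section 6.3 a binary minimizer receives only coefficients $\pm1$, at most $O((H+z)m)$ times in its whole history. The numbers representing $\infty$ therefore stay above $M/2$.

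*Time.* An operation descends only into classes whose cluster contains one of its vertices. By Lemma 14(b), it visits $\mathrm{poly}$ classes and patterns. At each binary pattern it makes $O(1)$ constrained queries. Each of these takes time $\mathrm{poly}$ by the same bound, and by Lemma 14(a) it triggers no further queries.

To report a minimizing set, follow the best pattern of each class. At a binary pattern, make constrained queries for the two best segments. ∎

### 6.3 Proof of Theorem 4

For each class of each cluster $C$, we keep a minimizer with objective $\mathrm{in}_C$. For each stored closed pattern, we keep a minimizer with objective $d$. The minima of the closed patterns are kept in a heap.

To build the minimizer of a pattern, copy the minimizers of the classes it uses. These account for the edges inside its split children. Every other edge that a variant can contribute to the objective lies in the boundary of one of the at most $q$ children meeting the pattern's local side. Add each such edge once, restricting to edges of $G[C]$ for an open pattern. By (H1), this takes at most $q^2k$ operations.

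A batch is processed as follows.

1. Update the tree $T$, the regions and the clusters. Determine the dirty and marked clusters.
2. Discard the classes of dirty or removed clusters, and the closed patterns that involve marked or removed clusters. By (D2), the surviving minimizers refer only to surviving clusters and classes.
3. For each updated edge $uv$, add $\pm[uv\in\partial X]$ to the surviving class minimizers of the clusters that contain both $u$ and $v$. Do the same for the surviving closed patterns that involve a cluster containing $u$ or $v$. No other objective changes.
4. Rebuild the classes of the dirty clusters and their minimizers, from the bottom up. Then store the new closed patterns, build their minimizers, and update the heap.

Step 3 takes time $\mathrm{poly}$ per edge, by Lemmas 9, 12 and 15. Steps 2 and 4 take time $k\cdot\mathrm{poly}$ per marked or removed cluster, and there are $(B/k)\cdot\mathrm{poly}$ of these. So the batch takes time $B\cdot\mathrm{poly}\le B\Gamma$. Construction is the same with all $O(m/k)$ clusters dirty, and it takes time $m\Gamma$.

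We report the minimum of the heap, or $\infty$ if the heap is empty. Every variant of a closed pattern is a nonempty proper subset of $V$, so a finite reported value is the value of a cut. By Lemma 13, it equals $\lambda$ whenever $\lambda\le1.01k$.

The minimizing set is a sum of at most $q^2$ clusters. The side of a vertex is the parity of the number of these clusters that contain it. The cut edges are the sum of their boundary lists, which takes time $k\cdot\mathrm{poly}$ to compute. This proves Theorem 4, and with it Theorem 1. ∎
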